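\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\mn}[1]{\|#1\|_{\mathfrak m}}

\title{Positive Ricci curvature without bilipschitz embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\geq6$, we construct a complete metric of positive Ricci curvature on $\R^n$ that has no bilipschitz embedding into any Hilbert space.
We also give compact counterparts, and so the embedding theorem for sectional curvature bounded below does not extend to Ricci curvature, contrary to a suggestion of Eriksson-Bique.
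\end{abstract}

\section{Introduction}

Given a family of Riemannian manifolds, or of their quotients, we ask whether its members embed into Hilbert space with uniformly bounded distortion.
A hypothesis on curvature is often enough:

\medskip
\noindent
\textbf{Flat tori.}
Every flat torus embeds with distortion bounded in terms of its dimension~\cite{KN,ART}.

\medskip
\noindent
\textbf{Orbit spaces.}
The same is true of $\R^n$ modulo any discrete group of isometries~\cite{EB}.

\medskip
\noindent
\textbf{Bounded curvature.}
A bounded subset of a complete manifold with sectional curvature in $[-1,1]$ embeds with distortion controlled by the dimension and the diameter~\cite{EB}.

\medskip
\noindent
\textbf{Curvature bounded below.}
The upper curvature bound can be dropped, and a complete manifold of nonnegative sectional curvature embeds globally~\cite{Zol}.

\medskip

None of these results needs a lower bound on volume.
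Eriksson-Bique suggested that a lower bound on Ricci curvature should also suffice; see Section~1.4 of~\cite{EB}.

\begin{problem}
\label{prob.main}
Does every subset of diameter at most $\Delta$ in a complete $n$-manifold with $\Ric\geq-(n-1)$ embed into Euclidean space with distortion bounded in terms of $n$ and $\Delta$?
\end{problem}

There are good reasons to expect this.
Such subsets are uniformly doubling, so their snowflakes embed~\cite{As}.
Also, limits of such manifolds are rectifiable~\cite{CC}, so differentiation at a generic point reveals no obstruction.
Nevertheless, the answer is no, even if the Ricci curvature is positive and the target is infinite dimensional.

\begin{theorem}
\label{thm.main}
The following hold for every $n\geq6$.
\begin{itemize}
\item[(a)]
There is a complete metric of positive Ricci curvature on $\R^n$ that has no bilipschitz embedding, and no quasi-isometric embedding, into any Hilbert space.
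\item[(b)]
There are metrics of positive Ricci curvature on $S^{n-2}\times S^2$ whose embeddings into Hilbert space require arbitrarily large distortion.
\item[(c)]
There is a compact Gromov--Hausdorff limit of closed $n$-manifolds with $\Ric\geq-(n-1)$ that has no bilipschitz embedding into any Hilbert space.
\end{itemize}
\end{theorem}

Rescaling the manifolds in (b) to have diameter $\Delta$ settles Problem~\ref{prob.main}.
Our proofs also reach beyond Hilbert space.
Put
\[
q(6):=\tfrac83,
\qquad
q(n):=\min\{1+\sqrt{n-3},\,4\}\quad\text{for }n\geq7.
\]

\begin{theorem}
\label{thm.banach}
If $n\geq6$ and $2\leq q<q(n)$, then Theorem~\ref{thm.main} holds with $q$-uniformly convex Banach spaces in place of Hilbert spaces.
In particular, for $n\geq12$ and any $p\in(1,4)$, it holds with target $L^p$.
\end{theorem}

Section~\ref{sec.prelim} fixes terminology.
Section~\ref{sec.obstruction} describes a family of snowflaked lines that is twisted by an amount $\lambda_k$ at the $k$th scale, and shows that it can embed into Hilbert space only if $\sum_k\lambda_k^{2\theta}<\infty$, where $\theta<1$ is the snowflake exponent.
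Section~\ref{sec.twist} shows that positive Ricci curvature tolerates such twisting as soon as $\sum_k\lambda_k^2$ is small.
Sections~\ref{sec.complete} and~\ref{sec.compact} use the gap between these two conditions to prove Theorems~\ref{thm.main} and~\ref{thm.banach}.
Section~\ref{sec.L1} treats the target $L^1$ and records what remains open.

\subsection{Related work}

Our argument relates to three lines of research.

\subsubsection{Bilipschitz invariant theory}

Cahill, Iverson and Mixon~\cite{CIM} study bilipschitz embeddings of orbit spaces; see also~\cite{BDMQV,DR}.
They obtain lower bounds by planting a well-understood metric space inside the space of interest, such as a circle with a translation-invariant metric, and they transfer lower bounds between spaces through finite subsets.
In Section~8 of~\cite{CIM}, which builds on Andoni, Neiman and Naor~\cite{ANN}, the planted space is a snowflaked expander, and the point is that the cost of planting grows more slowly than the obstruction.
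Our argument has a similar structure.
Here the planted space is a union of orbits of an isometric $\R$-action, and the cost is the stretching needed to keep the Ricci curvature positive.

\subsubsection{Positive Ricci curvature}

Doubly warped products with a shrinking line go back to Nabonnand~\cite{Nab}, and Wei~\cite{Wei} replaced the line by a nilpotent Lie group.
Pan and Wei~\cite{PW} observed that the orbits in such manifolds are snowflaked at large scales, and Pan~\cite{Pan} gave a version on spheres.
Warping a flat factor by a function with a positive limit appears in work of Kasue and Washio~\cite{KW}.
We use all of these ideas, and what we add is the twist at many scales.
To our knowledge, no complete manifold of nonnegative Ricci curvature was previously known to fail to embed.

Eriksson-Bique~\cite{EB} states the case of Problem~\ref{prob.main} with a lower volume bound as a separate conjecture, and the preprint~\cite{OAI} announces bilipschitz charts at regular points in that setting.
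Our examples collapse when rescaled, and we make no claim about that conjecture.

\subsubsection{Vertical versus horizontal inequalities}

The Heisenberg group has no bilipschitz embedding into Euclidean space~\cite{Pansu,Semmes}.
Quantitative versions compare the variation of a map along the center with its horizontal variation~\cite{ANT,LN,NY}.
Section~\ref{sec.obstruction} adapts the method of Austin, Naor and Tessera~\cite{ANT}, who average along the center and then apply uniform convexity.
We replace the linear function that defines the Heisenberg structure by a Weierstrass-type series, and this is what allows dimension six.

\section{Distortion and uniform convexity}
\label{sec.prelim}

A map $\Phi$ from a metric space $X$ to a Banach space $E$ has \textbf{distortion} at most $D$ if, after rescaling,
\[
D^{-1}d_X(p,p')\leq\|\Phi(p)-\Phi(p')\|\leq d_X(p,p')
\qquad\forall p,p'\in X.
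\]
We write $c_E(X)$ for the infimum of such $D$.
The map is a \textbf{quasi-isometric embedding} if these inequalities hold for some $D$ up to a bounded additive error.
For $q\geq2$, the space $E$ is \textbf{$q$-uniformly convex} if there is $\delta>0$ such that
\begin{equation}
\label{eq.convex}
\Big\|\frac{v+w}{2}\Big\|^q+\delta\,\Big\|\frac{v-w}{2}\Big\|^q
\leq\frac{\|v\|^q+\|w\|^q}{2}
\qquad\forall v,w\in E.
\end{equation}
Hilbert spaces satisfy this with $q=2$, and so Theorem~\ref{thm.main} is a special case of Theorem~\ref{thm.banach}.
For $1<p<\infty$, the space $L^p$ satisfies it with $q=\max\{p,2\}$; see~\cite{BCL}.

\begin{proposition}[cf.\ Proposition~31 in~\cite{CIM}]
\label{prop.finite}
Suppose $X$ has no bilipschitz embedding into any $q$-uniformly convex space.
Then $\sup\{c_E(S):S\subseteq X\text{ finite}\}=\infty$ for every such space $E$.
\end{proposition}

\begin{proof}
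Otherwise, the finite subsets containing a base point have embeddings with common bilipschitz bounds that send the base point to $0$.
Take an ultrafilter on these subsets that refines the order filter.
The resulting map embeds $X$ into an ultrapower of $E$, and the ultrapower inherits~\eqref{eq.convex}.
\end{proof}

\section{An obstruction from twisted lines}
\label{sec.obstruction}

An informal computation explains what to look for.

\begin{example}
Call a curve in $\R^3$ horizontal if $dz+\lambda x\,dy=0$ along it.
Suppose that horizontal curves have their planar length, and that a vertical displacement $t$ has size $|t|^{1/2}$.
The horizontal lift of a square of side $R$ fails to close by $\lambda R^2$, so its endpoints are at distance $\sqrt\lambda R$.
To separate them, the part of an embedding with vertical wavelength $\lambda R^2$ needs horizontal slope about $\sqrt\lambda$.
In Hilbert space, different wavelengths are orthogonal, so each scale adds about $\lambda$ to the squared Lipschitz constant.
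Meanwhile, the negative Ricci curvature caused by a twist of size $\lambda$ is only of order $\lambda^2$.
\end{example}

We now make the first half of this precise for other snowflake exponents.
Fix $\alpha\in(0,1)$ and a multiple $Q$ of $4$ with $Q^{1-\alpha}\geq10$, and put
\[
\theta:=\frac1{1+\alpha},
\qquad
R_k:=Q^k.
\]
A finite or infinite sequence $\lambda=(\lambda_0,\lambda_1,\ldots)$ in $(0,\frac14]$ is \textbf{admissible} if the ratios of consecutive terms lie in $[\frac12,2]$.
For such a sequence, define
\[
W_\lambda(x):=\sum_k\lambda_kR_k^\alpha\sin\Big(\frac{\pi x}{2R_k}\Big),
\qquad
t_k:=\lambda_kR_k^{1+\alpha}.
\]
Since $\alpha<1$, the series converges locally uniformly with all derivatives.
Consider the following bijections of $\Omega:=\Z^2\times\R$:
\begin{gather*}
\xi(x,y,z)=(x+1,y,z),
\qquad
\eta(x,y,z)=(x,y+1,z-W_\lambda(x)),\\
\zeta_t(x,y,z)=(x,y,z+t).
\end{gather*}
Each $\zeta_t$ commutes with $\xi$ and $\eta$.
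For a bijection $g$ of $\Omega$, we write $\partial_g\Phi:=\Phi\circ g-\Phi$.

\begin{theorem}
\label{thm.obstruction}
Let $E$ satisfy~\eqref{eq.convex}, let $\lambda$ be admissible, and take $D\geq1$ and $T\in(0,\infty]$.
Suppose $\Phi\colon\Omega\to E$ satisfies the following at every point:
\begin{itemize}
\item[(i)] $\|\partial_\xi\Phi\|\leq1$ and $\|\partial_\eta\Phi\|\leq1$,
\item[(ii)] $\|\partial_{\zeta_t}\Phi\|\leq|t|^\theta+1$ for all $t\in\R$, and
\item[(iii)] $\|\partial_{\zeta_t}\Phi\|\geq D^{-1}|t|^\theta-1$ whenever $|t|\leq T$.
\end{itemize}
Then there is $L\in\mathbb N$, depending only on $\alpha$ and $D$, such that
\[
\sum_{k\,:\,2^L\leq t_k\leq T/2}\lambda_k^{q\theta}\leq\frac{(64DL)^q}{\delta}.
\]
\end{theorem}

The proof uses the following estimate of how far a horizontal square is from closing.

\begin{lemma}
\label{lem.square}
Put $g_k^\pm:=\eta^{-R_k}\xi^{\mp R_k}\eta^{R_k}\xi^{\pm R_k}$.
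For every $p\in\Omega$, at least one of $g_k^+(p)$ and $g_k^-(p)$ equals $\zeta_t(p)$ for some $t$ with $t_k/2\leq|t|\leq2t_k$.
\end{lemma}

\begin{proof}
For $p=(x,y,z)$, we have $g_k^\pm(p)=\zeta_t(p)$ with $t=R_k\big(W_\lambda(x)-W_\lambda(x\pm R_k)\big)$.
The terms of $W_\lambda$ with index $i<k$ contribute nothing, since their period $4R_i$ divides $R_k$.
The terms with $i>k$ contribute at most
\[
\frac\pi2\sum_{i>k}\lambda_iR_i^{\alpha-1}R_k^2
\leq\frac\pi2\,t_k\sum_{j\geq1}(2Q^{\alpha-1})^j
\leq\frac{t_k}{2}
\]
in absolute value.
The $k$th term contributes $t_k(\sin\phi\mp\cos\phi)$, where $\phi=\pi x/(2R_k)$.
For one choice of sign, its absolute value is $t_k(|\sin\phi|+|\cos\phi|)\in[t_k,\sqrt2\,t_k]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.obstruction}]
The maps $(x,y,z)\mapsto(x+a,y+b,z+\varphi(x))$ with $a,b\in\Z$ and $\varphi\colon\Z\to\R$ form a solvable group, which contains $\xi$, $\eta$ and every $\zeta_t$.
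Solvable groups are amenable, so $\ell^\infty(\Omega)$ has a mean $\mathfrak m$ that is invariant under this group.
For bounded $G\colon\Omega\to E$, put $\mn{G}:=\mathfrak m(\|G\|^q)^{1/q}$.
This is an invariant seminorm.
Since $\partial_{gg'}G=(\partial_gG)\circ g'+\partial_{g'}G$, we have
\begin{equation}
\label{eq.word}
\mn{\partial_{gg'}G}\leq\mn{\partial_gG}+\mn{\partial_{g'}G},
\qquad
\mn{\partial_{g^{-1}}G}=\mn{\partial_gG}.
\end{equation}

First, we distribute the horizontal variation of $\Phi$ among vertical scales.
For $j\geq0$, put
\[
\Phi_j:=2^{-j}\sum_{i=0}^{2^j-1}\Phi\circ\zeta_i,
\qquad
e_j:=\mn{\partial_\xi(\Phi_j-\Phi_{j+1})}+\mn{\partial_\eta(\Phi_j-\Phi_{j+1})}.
\]
Then $\Phi_{j+1}=\frac12(\Phi_j+\Phi_j\circ\zeta_{2^j})$.
For $g\in\{\xi,\eta\}$, apply~\eqref{eq.convex} to $\partial_g\Phi_j$ and $(\partial_g\Phi_j)\circ\zeta_{2^j}$ and take the mean to get
\[
\delta\,\mn{\partial_g(\Phi_j-\Phi_{j+1})}^q
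\leq\mn{\partial_g\Phi_j}^q-\mn{\partial_g\Phi_{j+1}}^q.
\]
The right-hand side telescopes, and so (i) gives
\begin{equation}
\label{eq.budget}
\sum_{j\geq0}e_j^q\leq\frac{2^q}{\delta}.
\end{equation}

Next, we locate the vertical variation.
By (ii), at every point and for every $t\in\R$,
\begin{equation}
\label{eq.tails}
\|\Phi-\Phi_j\|\leq2\cdot2^{j\theta},
\qquad
\|\partial_{\zeta_t}\Phi_j\|\leq2+2|t|\,2^{j(\theta-1)}.
\end{equation}
For the second bound, split the displacement $t$ into at most $|t|$ unit steps and one shorter step, and use the identity $\partial_{\zeta_1}\Phi_j=2^{-j}\partial_{\zeta_{2^j}}\Phi$.
Since $0<\theta<1$, we may choose $L$ so that
\[
7\cdot2^{-L\theta}+8\cdot2^{-L(1-\theta)}\leq\frac1{4D}.
\]
Take any $k$ with $2^L\leq t_k\leq T/2$.
Put $j_k:=\lfloor\log_2t_k\rfloor\geq L$ and $\Psi_k:=\Phi_{j_k-L}-\Phi_{j_k+L}$.
If $t_k/2\leq|t|\leq2t_k$, then (iii) and~\eqref{eq.tails} give
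\begin{align*}
\|\partial_{\zeta_t}\Psi_k\|
&\geq\frac{t_k^\theta}{2D}-3-4\cdot2^{(j_k-L)\theta}-4t_k\,2^{(j_k+L)(\theta-1)}\\
&\geq t_k^\theta\Big(\frac1{2D}-7\cdot2^{-L\theta}-8\cdot2^{-L(1-\theta)}\Big)
\geq\frac{t_k^\theta}{4D}.
\end{align*}

Finally, we compare the two.
By Lemma~\ref{lem.square}, $\|\partial_{g_k^+}\Psi_k\|+\|\partial_{g_k^-}\Psi_k\|\geq t_k^\theta/(4D)$ at every point.
Each $g_k^\pm$ is a word with $2R_k$ letters $\xi^{\pm1}$ and $2R_k$ letters $\eta^{\pm1}$.
Thus, \eqref{eq.word} yields
\[
\frac{\lambda_k^\theta R_k}{4D}
=\frac{t_k^\theta}{4D}
\leq\mn{\partial_{g_k^+}\Psi_k}+\mn{\partial_{g_k^-}\Psi_k}
\leq4R_k\sum_{j=j_k-L}^{j_k+L-1}e_j.
\]
The integers $j_k$ are distinct since $t_{k+1}\geq2t_k$, so each $j$ occurs in at most $2L$ of these sums.
H\"older's inequality then gives $\sum_k\lambda_k^{q\theta}\leq(16D)^q(2L)^q\sum_je_j^q$, where $k$ ranges over the stated indices.
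Now apply~\eqref{eq.budget}.
\end{proof}

\section{Twisting with positive Ricci curvature}
\label{sec.twist}

We start from a manifold of the type used in~\cite{Nab,Wei,PW}.
Fix an integer $m\geq2$ and numbers $\gamma\in(0,1)$ and $\alpha>0$ such that
\begin{equation}
\label{eq.parameters}
m\gamma(1-\gamma)>\alpha(1+\alpha),
\qquad
\beta:=m(1-\gamma)-\alpha>1.
\end{equation}
Let $r$ denote the radial coordinate on $\R^{m+1}$, and put
\[
\rho:=\sqrt{1+r^2},
\qquad
f:=r\rho^{-\gamma},
\qquad
h:=\rho^{-\alpha},
\qquad
g_\circ:=dr^2+f^2g_{S^m}.
\]
Then $g_\circ$ is a smooth complete metric on $\R^{m+1}$.
Let $Y$ denote $\R^{m+1}\times\R$ with the metric $g_Y:=g_\circ+h^2dz^2$.

\begin{proposition}
\label{prop.Y}
There is $b>0$ such that $\Ric_Y\geq b\rho^{-2}g_Y$.
\end{proposition}

This is a known type of computation, and we carry it out in Appendix~\ref{app.Y}.
The main result of this section says that $Y$ can be twisted over a flat factor $\R^\nu$, provided the twist is square summable over dyadic scales.
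From now on, $C$ and $C'$ denote constants that depend only on $m$, $\gamma$, $\alpha$, $\nu$ and $Q$.

\begin{theorem}
\label{thm.twist}
For each $\nu\in\mathbb N$, there is $\kappa>0$ with the following property.
Given nonnegative numbers $(\omega_j)_{j\geq0}$ with $0<\sum_j\omega_j^2\leq\kappa^2$, there is a smooth radial function $u\colon\R^{m+1}\to(0,1]$ such that the following hold.
\begin{itemize}
\item[(a)]
As a function on $Y$, it satisfies $\Delta_Yu<0$ and $\rho|\nabla u|+\rho^2|\nabla^2u|\leq Cu$, and $u\to0$ as $r\to\infty$.
\item[(b)]
Let $A$ be any smooth $1$-form on $\R^{m+1}\times\R^\nu$ such that, in the product metric $g_\circ+|dw|^2$,
\begin{equation}
\label{eq.small}
\rho^{1-\alpha}|dA|+\rho^{2-\alpha}|\nabla dA|\leq\omega_j
\qquad\text{whenever }2^j\leq\rho<2^{j+1}.
\end{equation}
Then
\[
g_A:=g_\circ+(1+u)^{2/\nu}|dw|^2+h^2(dz+A)^2
\]
is a complete metric of positive Ricci curvature on $\R^{m+1}\times\R^\nu\times\R$.
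\end{itemize}
\end{theorem}

We will use two standard sets of formulas; see Chapter~9 of~\cite{Besse}.
First, consider a warped product $g_Y+a^2g_N$, where $N$ has dimension $\nu$ and $\Ric_N=\varkappa g_N$.
Its Ricci tensor has no mixed terms, and on unit vectors $v$ it equals
\begin{equation}
\label{eq.warped}
\Ric_Y(v,v)-\frac{\nu}{a}\nabla^2a(v,v)\quad\text{along }Y,
\qquad
\frac{\varkappa}{a^2}-\frac{\Delta_Y(a^\nu)}{\nu a^\nu}\quad\text{along }N.
\end{equation}
Second, consider $g_B+h^2(dz+A)^2$, where $h$ and $A$ are defined on $B$.
Put $F:=dA$ and $e_0:=h^{-1}\partial_z$, and lift an orthonormal frame $(e_i)$ of $B$ horizontally.
Summing over repeated indices,
\begin{equation}
\label{eq.KK}
\begin{gathered}
\Ric_{ij}=(\Ric_B)_{ij}-\frac{\nabla_i\nabla_jh}{h}-\frac{h^2}{2}F_{ik}F_{jk},
\qquad
\Ric_{00}=-\frac{\Delta_Bh}{h}+\frac{h^2}{4}F_{ij}F_{ij},\\
|\Ric_{0i}|=\frac1{2h^2}\big|\nabla_j(h^3F_{ij})\big|.
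\end{gathered}
\end{equation}
What matters is that the only terms linear in $F$ involve $e_0$, a direction in which $Y$ has curvature to spare.

\begin{proof}[Proof of Theorem~\ref{thm.twist}]
Put $\sigma:=(\beta-1)/2>0$, and for $R\geq1$, define $\psi_R:=(1+r^2/R^2)^{-\sigma/2}$.
Then
\[
\psi_R'=-\frac{\sigma r\,\psi_R}{R^2+r^2},
\qquad
\psi_R''=\frac{\sigma\psi_R}{R^2+r^2}\Big(-1+\frac{(2+\sigma)r^2}{R^2+r^2}\Big).
\]
We also have $rf'/f=1-\gamma r^2/\rho^2$ and $rh'/h=-\alpha r^2/\rho^2$, and so $r(mf'/f+h'/h)\geq\beta$.
The Hessian of $\psi_R$ on $Y$ has eigenvalues $\psi_R''$, $\psi_R'f'/f$ and $\psi_R'h'/h$, with multiplicities $1$, $m$ and $1$.
It follows that
\[
\rho|\nabla\psi_R|+\rho^2|\nabla^2\psi_R|\leq C\psi_R,
\qquad
\Delta_Y\psi_R\leq\frac{\sigma(1+\sigma-\beta)\psi_R}{R^2+r^2}=-\frac{\sigma^2\psi_R}{R^2+r^2}.
\]
Define
\[
u:=\Lambda\sum_{j\geq0}\omega_j^2\,\psi_{2^j},
\]
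where $\Lambda$ and $\kappa$ will be chosen subject to $\Lambda\kappa^2\leq1$.
No constant below depends on this choice.
The series converges with all derivatives, $0<u\leq\Lambda\kappa^2$, and (a) holds.

For (b), fix a point with $2^j\leq\rho<2^{j+1}$, and put $\omega:=\omega_j$ and $P:=-\rho^2\Delta_Yu/(2\nu)>0$.
At this point, $\psi_{2^j}\geq5^{-\sigma/2}$ and $4^j+r^2\leq2\rho^2$.
Hence $P\geq b'\Lambda\omega^2$ for a constant $b'>0$.

Put $a:=(1+u)^{1/\nu}\in[1,2]$ and $g_B:=g_\circ+a^2|dw|^2$.
The Levi-Civita connections of $g_B$ and of the product metric differ by a tensor of norm at most $C/\rho$.
Thus, \eqref{eq.small} holds in the metric $g_B$ with $C\omega$ in place of $\omega$.
Since $|\nabla h|\leq\alpha h/\rho$, the terms of~\eqref{eq.KK} that are linear in $F$ are at most $C\omega/\rho^2$, and those that are quadratic in $F$ are at most $C\omega^2/\rho^2$.
The remaining terms form the Ricci tensor for $A=0$, which is given by~\eqref{eq.warped} with $\varkappa=0$.

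Write a tangent vector as an orthogonal sum $v=v_1+v_2$, where $v_2$ is its component in the horizontal lift of $\R^\nu$.
Then $v_1$ includes the $e_0$-component of $v$.
Proposition~\ref{prop.Y} and the above estimates give
\begin{align*}
\rho^2\Ric(v,v)
&\geq(b-C\Lambda\kappa^2)|v_1|^2+P|v_2|^2-C\omega^2|v|^2-C\omega|v_1||v|\\
&\geq\Big(\frac b2-C\Lambda\kappa^2-C'\kappa^2\Big)|v_1|^2+(P-C'\omega^2)|v_2|^2,
\end{align*}
where the last step uses $C\omega|v_1||v|\leq\frac b2|v_1|^2+\frac{C^2}{2b}\omega^2|v|^2$.
Take $\Lambda:=2C'/b'$, so that the second coefficient is at least $P/2$.
Then take $\kappa$ so small that $\Lambda\kappa^2\leq1$ and the first coefficient is positive.
This proves $\Ric>0$.

Finally, a path of finite length projects into a compact subset of the complete base.
Over this subset, $|dz|$ is bounded, so the path stays in a compact set.
Hence $g_A$ is complete.
\end{proof}

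\section{Complete examples}
\label{sec.complete}

In this section and the next, fix $n\geq6$ and $2\leq q<q(n)$, and put $m:=n-4$ and $\nu:=2$.
Choose $\alpha$ with
\[
q<2(1+\alpha)<q(n).
\]
Then $\alpha\in(0,1)$ and $q\theta<2$.
If $n=6$, then $\alpha<\frac13$, and~\eqref{eq.parameters} holds with $\gamma=\frac13$.
If $n\geq7$, then $2(1+\alpha)<1+\sqrt{m+1}\leq m$, and~\eqref{eq.parameters} holds with $\gamma=\frac12$.

Fix a smooth $\chi\colon[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$, and write $w=(x,y)$.
Given an admissible sequence $\lambda$, define
\[
A_k:=\lambda_kR_k^\alpha\,\chi\Big(\frac r{R_k}\Big)\sin\Big(\frac{\pi x}{2R_k}\Big)\,dy,
\qquad
A_\lambda:=\sum_kA_k,
\qquad
A_\lambda^{(K)}:=\chi\Big(\frac{|w|}{R_K}\Big)\sum_{k\leq K}A_k.
\]
The form $A_\lambda$ is smooth, and it equals $W_\lambda(x)\,dy$ along $\{r=0\}$.
The forms $A_\lambda^{(K)}$ have compact support and converge to $A_\lambda$ locally uniformly.

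\begin{lemma}
\label{lem.small}
There is $\epsilon_0>0$ such that if $\sum_k\lambda_k^2\leq\epsilon_0^2$, then $A_\lambda$ and all $A_\lambda^{(K)}$ satisfy~\eqref{eq.small} for a single sequence $(\omega_j)$ with $0<\sum_j\omega_j^2\leq\kappa^2$.
\end{lemma}

\begin{proof}
In the product metric, $dy$ is parallel and $|\nabla^2r|\leq C/r$.
Hence $|dA_k|\leq C\lambda_kR_k^{\alpha-1}$ and $|\nabla dA_k|\leq C\lambda_kR_k^{\alpha-2}$.
The same bounds hold for $\chi(|w|/R_K)A_k$ when $K\geq k$.
These forms vanish unless $\rho\leq3R_k$, and so~\eqref{eq.small} holds with
\[
\omega_j:=C\sum_{k\,:\,2^j\leq3R_k}\Big(\frac{2^j}{R_k}\Big)^{1-\alpha}\lambda_k.
\]
Since $\alpha<1$, the matrix taking $\lambda$ to $\omega$ has bounded row and column sums.
Schur's test gives $\sum_j\omega_j^2\leq C\sum_k\lambda_k^2$.
\end{proof}

For such $\lambda$, let $M_\lambda$ denote $\R^n$ with the metric $g_{A_\lambda}$ from Theorem~\ref{thm.twist}.
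Translation in $z$ is an isometric action of $\R$, whose orbit space is bilipschitz to the nonnegatively curved manifold $(\R^{m+1},g_\circ)\times\R^2$.
The obstruction will come from the way the orbits fit together.
We identify $\{r=0\}\subseteq M_\lambda$ with $\R^3$.

\begin{lemma}
\label{lem.distance}
For $p=(x,y,z)\in\R^3\subseteq M_\lambda$ and $s,t\in\R$, the following hold.
\begin{itemize}
\item[(a)]
The points $(x+s,y,z)$ and $(x,y+s,z-sW_\lambda(x))$ are within distance $2|s|$ of $p$.
\item[(b)]
The distance from $p$ to $(x,y,z+t)$ lies between $C^{-1}|t|^\theta-1$ and $3|t|^\theta$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), the form $dz+A_\lambda$ vanishes along the straight segments from $p$ to these points, and $1+u\leq2$.

For the upper bound in (b), move radially to $r=|t|^\theta$, translate $z$ by $t$, and return.
The middle leg has length at most $|t|^{1-\alpha\theta}=|t|^\theta$.

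For the lower bound, take any path of length $\ell$ between the two points.
Along it, $r\leq\ell$, the coordinate $x$ varies by at most $\ell$, and $\int|dy|\leq\ell$.
Thus,
\[
\Big|\int(dz+A_\lambda)\Big|\leq\ell(1+\ell)^\alpha,
\qquad
\Big|\int A_k\Big|\leq R_k^\alpha\,\ell.
\]
If $R_k\geq1+\ell$, then $\chi(r/R_k)=1$ along the path.
Since $\int dy=0$, we may subtract the initial value of the sine to get $|\int A_k|\leq\frac\pi2R_k^{\alpha-1}\ell^2$.
We use this bound when $R_k\geq1+\ell$ and the previous one otherwise.
Summing two geometric series gives $|t|=|\int dz|\leq C(1+\ell)^{1+\alpha}$, which rearranges to the claim.
\end{proof}

It remains to choose $\lambda$.
For $k\geq0$, put
\[
\mu_k:=\frac{\epsilon}{\sqrt{k+1}\,\log(k+3)},
\]
where $\epsilon>0$ is so small that $\mu_0\leq\frac14$ and $\sum_k\mu_k^2\leq\epsilon_0^2$.
Then $\mu$ is admissible, and since $q\theta<2$,
\begin{equation}
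\label{eq.diverge}
\sum_k\mu_k^{q\theta}=\infty.
\end{equation}

\begin{proof}[Proof of Theorems~\ref{thm.main} and~\ref{thm.banach}, part (a)]
The manifold $M_\mu$ is complete with positive Ricci curvature.
Suppose it has a quasi-isometric embedding into a $q$-uniformly convex space.
By Lemma~\ref{lem.distance}, a small multiple of the restriction to $\Omega\subseteq\R^3$ satisfies the hypotheses of Theorem~\ref{thm.obstruction} with $\lambda=\mu$, $T=\infty$ and some $D$.
Since $t_k\to\infty$, a tail of the series~\eqref{eq.diverge} converges, a contradiction.
\end{proof}

\section{Compact examples}
\label{sec.compact}

For part (b), we plant large pieces of $M_\mu$ in closed manifolds.
The plane will be replaced by a large sphere, and $Y$ will be closed up by the following result (cf.~\cite{Pan}), whose proof is in Appendix~\ref{app.close}.

\begin{proposition}
\label{prop.close}
For every $r_0\geq1$, there are a number $\Pi\geq2\pi/|h'(r_0)|$ and a metric of positive Ricci curvature on $S^{m+2}$ that contains the region $\{r\leq r_0\}$ of $Y$, with $z$ taken modulo $\Pi$.
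\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm.main} and~\ref{thm.banach}, part (b)]
Let $u$ be the function that defines $M_\mu$.
For large $\ell$, let $Y_\ell$ be the sphere from Proposition~\ref{prop.close} with $r_0=3\ell$.
Its period $\Pi$ tends to infinity with $\ell$.
Put $u_\ell:=\chi(r/\ell)u$, extended by zero, let $S^2_\ell$ be the round sphere of radius $\ell$, and consider the metric
\[
g_{Y_\ell}+(1+u_\ell)\,g_{S^2_\ell}
\]
on $S^{n-2}\times S^2$.
We check that it has positive Ricci curvature using~\eqref{eq.warped} with $\varkappa=\ell^{-2}$.
Where $r\leq\ell$, this follows from the case $A=0$ of Theorem~\ref{thm.twist}(b), since $\varkappa$ only adds a positive term.
Where $\ell\leq r\leq2\ell$, Theorem~\ref{thm.twist}(a) gives $|\nabla u_\ell|^2+|\nabla^2u_\ell|=o(\ell^{-2})$, which is dominated by both $b\rho^{-2}$ and $\varkappa$.
Elsewhere, the metric is a product of two metrics of positive Ricci curvature.

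Now fix $K$.
Let $w=(x,y)$ be normal coordinates on $S^2_\ell$, and replace $dz$ by $dz+A_\mu^{(K)}$.
For large $\ell$, this defines a smooth closed Riemannian manifold $N_{K,\ell}$.
The change takes place over a compact subset of $\R^{m+1}\times\R^2$ that does not depend on $\ell$.
Over any compact subset, the metric is invariant in $z$ and converges smoothly to $g_{A_\mu^{(K)}}$ as $\ell\to\infty$.
This limit has positive Ricci curvature by Lemma~\ref{lem.small} and Theorem~\ref{thm.twist}, and hence so does $N_{K,\ell}$ for large $\ell$.

Letting $K\to\infty$ with $\ell$ growing quickly enough, we obtain manifolds $N_K$ of positive Ricci curvature such that every compact subset of $M_\mu$ eventually lies in $N_K$, with the metric tensors converging uniformly.
Since $M_\mu$ is complete, distances converge as well.
Thus, $\liminf_Kc_E(N_K)\geq c_E(S)$ for every finite $S\subseteq M_\mu$.
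By part (a) and Proposition~\ref{prop.finite}, $c_E(N_K)\to\infty$ for every $q$-uniformly convex $E$.
\end{proof}

For part (c), we reverse the sequence $\mu$, so that the twists accumulate at small scales.

\begin{proof}[Proof of Theorems~\ref{thm.main} and~\ref{thm.banach}, part (c)]
Put $\lambda^K:=(\mu_K,\mu_{K-1},\ldots,\mu_0)$ and $R:=R_K$.
First, we turn $M_{\lambda^K}$ into a closed manifold.
Where $r\geq2R$, the twist vanishes, and the metric is a multiply warped product over the $r$-axis.
Replace each $\varphi\in\{\log f,\log h,\log(1+u)\}$ in this region by
\[
\varphi(3R)+\chi\Big(\frac r{3R}\Big)\big(\varphi-\varphi(3R)\big).
\]
These functions are unchanged for $r\leq3R$ and constant for $r\geq6R$.
In between, their first and second derivatives are at most $C/R$ and $C/R^2$ in absolute value.
Since the fibers have nonnegative curvature, the new metric has $\Ric\geq-C/R^2$.
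Double the region $\{r\leq7R\}$ along its boundary.
Then take $x$ and $y$ modulo $4R$, and $z$ modulo $R^{1+\alpha}$; these translations are isometries.
Call the resulting closed manifold $X_K$.

The upper bounds in Lemma~\ref{lem.distance} persist in $X_K$.
Indeed, after reducing $t$ modulo $R^{1+\alpha}$, the paths used there stay in $\{r\leq R\}$.
In particular, $X_K$ has diameter at most $CR$.
The lower bound persists for $|t|\leq R^{1+\alpha}/2$.
Indeed, a path of length less than $R$ between the two points lifts to a path in $M_{\lambda^K}$ from $(x,y,z)$ to $(x,y,z+t')$ with $|t'|\geq|t|$, and any other path has length at least $R\geq|t|^\theta$.

By Gromov's precompactness theorem, a subsequence of the rescaled manifolds $R_K^{-1}X_K$ converges to a compact space $X$.
We realize this as Hausdorff convergence in a common compact space.
A further fixed rescaling would give $\Ric\geq-(n-1)$, so it suffices to show that $X$ does not embed.

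Fix $J$, and for $K>J$, put $s:=R_{K-J}$.
If $x\in\Z$, then the terms of $W_{\lambda^K}(sx)$ with index less than $K-J$ vanish, and so
\[
W_{\lambda^K}(sx)=s^\alpha\,W_{\lambda^J}(x).
\]
Define $\iota_J\colon\Omega\to X$ by letting $\iota_J(x,y,z)$ be the limit of the points $(sx,sy,s^{1+\alpha}z)\in R_K^{-1}X_K$ along a nonprincipal ultrafilter on the subsequence.
Let $\eta$ be defined by $\lambda^J$.
Then the above distance estimates give
\[
R_J\,d_X(\iota_Jp,\iota_Jgp)\leq2\quad\text{for }g\in\{\xi,\eta\},
\qquad
C^{-1}|t|^\theta\leq R_J\,d_X(\iota_Jp,\iota_J\zeta_tp)\leq3|t|^\theta,
\]
where the lower bound requires $|t|\leq T:=R_J^{1+\alpha}/2$.

Suppose $\Phi$ is a bilipschitz embedding of $X$ into a $q$-uniformly convex space, scaled to be $1$-Lipschitz.
Then $\frac13R_J\,\Phi\circ\iota_J$ satisfies the hypotheses of Theorem~\ref{thm.obstruction} with $\lambda=\lambda^J$ and with $D$ independent of $J$.
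For each fixed $i$, the index $k=J-i$ has $\lambda_k=\mu_i$, and it satisfies $2^L\leq t_k\leq T/2$ once $J$ is large.
Letting $J\to\infty$ gives $\sum_i\mu_i^{q\theta}\leq(64DL)^q/\delta$, which contradicts~\eqref{eq.diverge}.
\end{proof}

\section{Embeddings into $L^1$}
\label{sec.L1}

Theorem~\ref{thm.obstruction} does not apply to $L^1$, but Theorem~\ref{thm.twist} lets us plant other obstructions.

\begin{theorem}
\label{thm.L1}
For every $n\geq15$, there is a complete metric of positive Ricci curvature on $\R^n$ that has no bilipschitz embedding into $L^1$.
\end{theorem}

Let $\mathbb H$ denote $\Z^2\times\Z^2\times\Z$ with the product $(x,y,z)(x',y',z')=(x+x',y+y',z+z'+x\cdot y')$.
Let $\Sigma$ consist of the first four coordinate vectors and their inverses, and put $Z:=(0,0,1)$.
We write $B_N$ for the ball of radius $N$ in the word metric.
Recall that $Z\in B_4$ and $|B_{7N}|\leq C|B_N|$.

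\begin{proposition}[Naor and Young~\cite{NY}]
\label{prop.NY}
Every finitely supported $\phi\colon\mathbb H\to L^1$ satisfies
\[
\bigg(\sum_{t=1}^\infty\frac1{t^2}\Big(\sum_{p\in\mathbb H}\|\phi(pZ^t)-\phi(p)\|\Big)^2\bigg)^{1/2}
\leq C\sum_{p\in\mathbb H}\sum_{s\in\Sigma}\|\phi(ps)-\phi(p)\|.
\]
\end{proposition}

For indicator functions, this is the main theorem of~\cite{NY}.
The stated form follows from the coarea formula and Minkowski's inequality.

\begin{proof}[Proof of Theorem~\ref{thm.L1}]
Take $m=n-6\geq9$, $\gamma=\frac12$, $\alpha=1$ and $\nu=4$, so that~\eqref{eq.parameters} holds.
Write $w=(x_1,x_2,y_1,y_2)$.
For $k\geq1$, put $N_k:=2^{16^k}$ and $\epsilon_k:=8^{-k}\epsilon$, where $\epsilon\in(0,1)$.
Choose points $w_k$ on the $y_1$-axis so that the closed balls of radius $20N_k$ about them are disjoint, and define
\[
A:=\sum_{k\geq1}\epsilon_k\,\chi\Big(\frac r{10N_k}\Big)\chi\Big(\frac{|w-w_k|}{10N_k}\Big)(x_1\,dy_1+x_2\,dy_2).
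\]
Then~\eqref{eq.small} holds with $\omega_j:=C\max\{\epsilon_k:2^j\leq30N_k\}$, and
\[
\sum_j\omega_j^2\leq C\sum_k\epsilon_k^2\log N_k\leq C\epsilon^2.
\]
For small $\epsilon$, Theorem~\ref{thm.twist} therefore gives a complete manifold $M=(\R^n,g_A)$ of positive Ricci curvature.

Fix a large $k$, write $N:=N_k$, and define $\iota\colon B_{7N}\to\{r=0\}$ by
\[
\iota(x,y,z):=\big(w_k+(x,y),\,-\epsilon_kz\big).
\]
The form $dz+A$ vanishes along the segment from $\iota(p)$ to $\iota(ps)$ for $s\in\Sigma$, so these points are within distance $2$.
Next, take $p\in B_N$ and an integer $t\in[\epsilon_k^{-1},N]$.
A path of length $\ell\leq N$ from $\iota(p)$ to $\iota(pZ^t)$ stays where both cutoffs equal $1$.
As in Lemma~\ref{lem.distance}, it follows that $\epsilon_kt\leq\ell(1+\ell)+2\ell^2$.
Since $1\leq\epsilon_kt\leq N$, we conclude that
\[
d_M\big(\iota(p),\iota(pZ^t)\big)\geq\tfrac13\sqrt{\epsilon_kt}.
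\]

Suppose $\Phi\colon M\to L^1$ has bilipschitz bounds $D^{-1}$ and $1$.
Let $\vartheta\colon\mathbb H\to[0,1]$ be $N^{-1}$-Lipschitz, equal to $1$ on $B_{5N}$, and zero outside $B_{6N}$.
Define $\phi:=\vartheta\cdot(\Phi\circ\iota-\Phi(\iota(0)))$, extended by zero.
Then $\|\phi(ps)-\phi(p)\|\leq16$ for $s\in\Sigma$, and this difference vanishes unless $p\in B_{7N}$.
Proposition~\ref{prop.NY} gives
\[
\frac{|B_N|}{3D}\bigg(\sum_{\epsilon_k^{-1}\leq t\leq N}\frac{\epsilon_k}{t}\bigg)^{1/2}\leq C|B_{7N}|\leq C'|B_N|.
\]
The sum is asymptotic to $\epsilon_k\log N_k=2^k\epsilon\log2$, which is unbounded in $k$.
This is a contradiction.
\end{proof}

In dimension two, Ricci and sectional curvature agree, so Problem~\ref{prob.main} has a positive answer by~\cite{Zol}.
Our construction needs two flat directions in addition to the four dimensions of $Y$, and it gives no obstruction when $q\geq4$.
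We leave the remaining cases open.

\begin{problem}
Does every complete manifold of nonnegative Ricci curvature in dimension $3$, $4$ or $5$ have a bilipschitz embedding into Hilbert space?
In arbitrary dimension, does every such manifold have a bilipschitz embedding into $L^4$?
\end{problem}

\appendix

\section{Proof of Proposition~\ref{prop.Y}}
\label{app.Y}

The Ricci tensor of $dr^2+f^2g_{S^m}+h^2dz^2$ is diagonal.
Its eigenvalues in the radial, $z$ and spherical directions are
\begin{equation}
\label{eq.doubly}
-m\frac{f''}f-\frac{h''}h,
\qquad
-\frac{h''}h-m\frac{f'h'}{fh},
\qquad
-\frac{f''}f-\frac{f'h'}{fh}+(m-1)\frac{1-(f')^2}{f^2}.
\end{equation}
Put $\tau:=r^2/\rho^2\in[0,1)$.
Then $f'=\rho^{-\gamma}(1-\gamma\tau)\in(0,1]$, and
\begin{align*}
-\rho^2f''/f&=\gamma\big(3-(2+\gamma)\tau\big)\geq\gamma(1-\gamma),\\
-\rho^2h''/h&=\alpha\big(1-(2+\alpha)\tau\big)\geq-\alpha(1+\alpha),\\
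-\rho^2f'h'/(fh)&=\alpha(1-\gamma\tau)\geq\alpha(1-\gamma).
\end{align*}
After multiplying by $\rho^2$, the eigenvalues~\eqref{eq.doubly} are therefore at least
\[
m\gamma(1-\gamma)-\alpha(1+\alpha),
\qquad
\alpha(\beta-1),
\qquad
\gamma(1-\gamma),
\]
respectively.
All three are positive by~\eqref{eq.parameters}, and the bound extends to $r=0$ by continuity.

\section{Proof of Proposition~\ref{prop.close}}
\label{app.close}

We modify $f$ and $h$ beyond $r_0$.
The formulas in Appendix~\ref{app.Y} show that $h''>0$ for $r\geq1$.
On a short interval $[r_0,r_1]$, multiply $h''$ by a smooth cutoff that decreases from $1$ to $0$, and integrate twice to obtain $\tilde h$.
Then $0\leq\tilde h''\leq h''$, and $\tilde h$ is as close to $h$ in $C^1$ as we wish if the interval is short enough.
Hence the quantities~\eqref{eq.doubly} remain positive on $[r_0,r_1]$, and $h'(r_0)\leq\tilde h'(r_1)<0$.

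Continue $\tilde h$ linearly until it vanishes, say at $r_2$.
Extend $f|_{[0,r_1]}$ to a smooth function $\tilde f$ on $[0,r_2]$ such that $\tilde f''<0$ on $[r_1,r_2]$, while $\tilde f'$ is linear near $r_2$ and vanishes at $r_2$.
On $[r_1,r_2)$, we have
\[
\tilde f''<0,
\qquad
0<\tilde f'<1,
\qquad
\tilde h''=0,
\qquad
\tilde h'<0,
\]
and so the quantities~\eqref{eq.doubly} are positive.
Their limits at $r_2$ are also positive, since $\tilde f'\tilde h'/\tilde h\to\tilde f''(r_2)<0$.

Finally, take $z$ modulo $\Pi:=2\pi/|\tilde h'(r_2)|\geq2\pi/|h'(r_0)|$.
Near $r_2$, the coordinates $(r,z)$ describe a flat disc, on which $\tilde f$ is smooth.
The sphere $S^m$ collapses at $r=0$ and the circle collapses at $r=r_2$, so we obtain a smooth metric on $S^{m+2}$.

\end{document}
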